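\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Crossing changes and the number of prime summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\G}{G}
\DeclareMathOperator{\un}{u}
\DeclareMathOperator{\br}{b}
\DeclareMathOperator{\mr}{mr}
\DeclareMathOperator{\Ort}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Int}{Int}
\newcommand{\sm}{\setminus}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{dimlem}{The Dimension Lemma}
\newtheorem*{leadlem}{The Leading Term Lemma}
\newtheorem*{comlem}{The Commutation Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
In 1985, Scharlemann proved that a crossing change cannot turn the unknot into a composite knot. We extend this theorem to every bridge number: a crossing change on a $b$-bridge knot produces a knot with at most $b$ prime summands, and this bound is sharp. The obstruction lies in the knot group. Consequently, every knot whose group maps onto the group of a composite knot, preserving meridians, has unknotting number at least two, and the spin of every composite knot has Casson--Whitney number at least two. No assumption on determinants is needed. De Souza asked whether a sum of $n$ nontrivial knots requires $n$ crossing changes to be unknotted. We prove this for systems of crossing changes that satisfy a sparseness condition. The general question remains open.
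\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the interaction of two basic operations of classical knot theory, the crossing change and the connected sum. The unknotting number $\un(K)$ of a knot $K$ is the least number of crossing changes that turn $K$ into the unknot. It was long expected to be additive under connected sum. Brittenham and Hermiller disproved this in 2025, see~\cite{BH25}, and further counterexamples appear in~\cite{BH26,DKT26}. A weaker question of de Souza (see~\cite[Problem~1.69]{Kir97}) is still open: does a connected sum of $n$ nontrivial knots have unknotting number at least~$n$?

\medskip
For $n=2$ the answer is positive by a theorem of Scharlemann (see~\cite{Sch85}, and \cite{ST89,Zh91} for other proofs). For larger $n$ it is positive under additional assumptions on the summands, for instance when their determinants have a common prime divisor (see~\cite{Wen37}), or when they are copies of one knot with nontrivial Alexander polynomial (see~\cite{Ya08}).

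\medskip
The proofs of Scharlemann's theorem just cited are geometric and depend on the decomposing sphere. Two extensions are known to situations where there is no such sphere. Joseph, Klug, Ruppik, and Schwartz showed that if two knots both have determinant different from one, then the group of their sum cannot be abelianized by making two meridians commute (see~\cite{JKRS21} and~\cite[Corollary~8.8]{Jab26}). Imori, Park, and Taniguchi state the conjecture that every band sum of two nontrivial knots has unknotting number at least two. They prove it for slice band sums in which one summand has a nontrivial instanton concordance invariant (see~\cite{IPT26}).

\medskip
We show that Scharlemann's theorem is the first case of an inequality that holds for every pair of knots related by a crossing change. Denote by $\br(J)$ the bridge number of a knot $J$, and by $\mr(J)$ its meridional rank. We say that a knot \emph{covers} another one if there is an epimorphism from the group of the first onto the group of the second that takes meridians to meridians (see Definition~\ref{def:group}). Every knot covers itself.

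\begin{thm}[One crossing change]
\label{thm1}
Let $K$ be a knot that covers a connected sum of $n$ nontrivial knots, and let $J$ be obtained from $K$ by one crossing change. Then
$$\br(J)\ge\mr(J)\ge n.$$
If all $n$ summands have determinant one, then $\br(J)\ge\mr(J)\ge 2n-1$.
\end{thm}

In particular, a crossing change on a $b$-bridge knot produces at most $b$ prime summands. For $b=1$ this is Scharlemann's theorem. In general, one crossing change can lower both the bridge number and the meridional rank by an arbitrarily large amount (see~\cite{BCJTT17,BK20}), so the theorem does not follow from the values of these invariants on $K$.

\medskip
For several crossing changes we need a hypothesis. Enclose the $n$ summands in disjoint balls. A system of crossing changes is \emph{sparse} if any two of the changes either visit at most one of these balls in common, or both visit the same two balls and no others (see Definition~\ref{def:sparse}). The number of visits is not restricted, nor is the behavior inside the balls. For example, a system is sparse whenever each change visits at most two balls.

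\begin{thm}[Sparse systems]
\label{thm2}
Let $J$ be obtained from a connected sum of $n$ nontrivial knots by a sparse system of $k$ crossing changes. Then
$$\br(J)\ge\mr(J)\ge n-k+1.$$
In particular, if $J$ is the unknot, then $k\ge n$. If all $n$ summands have determinant one, then $\br(J)\ge\mr(J)\ge 2(n-k)+1$.
\end{thm}

All these bounds are attained. The case $n=2$ of our argument has the following two consequences.

\begin{thm}[Covers and band sums]
\label{thm3}
If $K$ covers a composite knot, then $\un(K)\ge2$. In particular, this holds for every band sum of two nontrivial knots along a homotopically trivial band \textup{(}see Definition~\ref{def:band}\textup{)}.
\end{thm}

\begin{thm}[Spun knots]
\label{thm4}
The spin of every composite knot has Casson--Whitney number at least two.
\end{thm}

For spun knots, Theorem~\ref{thm4} removes the assumption on determinants from the corresponding result of~\cite{JKRS21}. All four theorems apply to summands with trivial Alexander polynomial.

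\medskip
The proofs use representations that send meridians to reflections. By a theorem of Kronheimer and Mrowka, the group of every nontrivial knot has a nonabelian representation of this kind. We glue such representations of the summands along a common line. The scalar products between different summands can then be prescribed freely, so the glued representations are parametrized by a complex affine space. A representation survives a crossing change if a certain polynomial vanishes at the corresponding point. We show that either this polynomial is nonconstant, or the crossing change becomes invisible once a single summand is discarded.

\medskip
Imposing a relation by taking a root of a nonconstant polynomial is an idea of Baumslag, Morgan, and Shalen~\cite{BMS87} and of Fine, Howie, and Rosenberger~\cite{FHR88}, who work in $\mathrm{PSL}_2(\mathbb{C})$. The result of~\cite{JKRS21} rests on that idea. For two summands our argument is close to theirs, and the additional input is the theorem of Kronheimer and Mrowka. The sharp bounds for arbitrary $n$ come from gluing in a space whose dimension grows with $n$. Reflections and pseudo-reflections were used to bound the meridional rank in~\cite{BBK21,Cor14}, and our scalar products are a version of the cords of~\cite{Ng05,Cor15}.

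\medskip
We do not settle de Souza's question or the band sum conjecture in full. Without sparseness our polynomials share variables, and we do not know how to produce a common zero. A closely related group-theoretic conjecture is discussed in~\cite{Jab26}.

\section*{Structure of the paper}

Section~\ref{sec:prelim} fixes the notation for knot groups, connected sums, and band sums.

Section~\ref{sec:cross} describes the effect of crossing changes on the knot group and defines sparse systems.

Section~\ref{sec:refl} introduces reflection representations and contains the Dimension Lemma.

Section~\ref{sec:glue} constructs the glued representations and contains the Leading Term Lemma.

Section~\ref{sec:main} contains the Commutation Lemma and the proofs of Theorems~\ref{thm1}--\ref{thm4}.

\section{Preliminaries}\label{sec:prelim}

Here we collect the standard facts about knot groups that are used below. All knots are tame, oriented, and lie in $S^3$.

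\begin{definition}[knot group, meridional rank, covering]
\label{def:group}
Put $\G(K)=\pi_1(S^3\sm K)$, and let $\mu\in\G(K)$ be represented by a small positively oriented circle around $K$. A \emph{meridian} is a conjugate of $\mu$ or of $\mu^{-1}$. The \emph{meridional rank} $\mr(K)$ is the least number of meridians that generate $\G(K)$. A knot $K$ \emph{covers} a knot $K'$ if there is an epimorphism $\G(K)\to\G(K')$ taking meridians to meridians.
\end{definition}

\begin{remark}
The meridians of the bridges in a bridge presentation generate the knot group. Hence $\mr(K)\le\br(K)$.
\end{remark}

\begin{definition}[summand balls]
\label{def:balls}
Let $K=K_1\#\dots\#K_n$. \emph{Summand balls} for this decomposition are disjoint $3$-balls $B_1,\dots,B_n$ such that $K\cap B_i$ is a properly embedded arc of knot type $K_i$, and replacing all these arcs by unknotted ones gives the unknot.
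\end{definition}

The space $X_0=S^3\sm(K\cup\Int B_1\cup\dots\cup\Int B_n)$ has infinite cyclic fundamental group generated by $\mu$. The space $X_i=B_i\sm K$ has fundamental group $\G(K_i)$. It is attached to $X_0$ along a twice-punctured sphere whose core represents $\mu$. By van Kampen's theorem, $\G(K)$ is the free product of the groups $\G(K_i)$ amalgamated over $\langle\mu\rangle$.

For $S\subset\{1,\dots,n\}$ we denote by $G_S$ the subgroup generated by $\mu$ and the groups $\G(K_i)$ with $i\in S$. It is the fundamental group of
$$X_S=X_0\cup\bigcup_{i\in S}X_i.$$

\begin{definition}[band sum]
\label{def:band}
Let $K_1$ and $K_2$ be separated by a sphere $\Sigma$. A \emph{band sum} is a knot obtained by joining $K_1$ to $K_2$ along an embedded band, compatibly with the orientations. The band is \emph{homotopically trivial} if its core is homotopic to an arc crossing $\Sigma$ once, through paths with ends on $K_1$ and $K_2$ and interior disjoint from $K_1\cup K_2$. Such a band may be twisted, knotted, and tangled with itself.
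\end{definition}

\begin{lemma}[Homotopically trivial bands]
\label{lem:band}
A band sum $K$ of $K_1$ and $K_2$ along a homotopically trivial band covers $K_1\#K_2$.
\end{lemma}

\begin{proof}
The core of the band determines a pair $(m_1,m_2)$ of positive meridians in the group $\G(K_1)*\G(K_2)$ of the split link. Up to simultaneous conjugation, this pair depends only on the homotopy class of the core. Hence the quotient of the link group by the relation $m_1=m_2$ is $\G(K_1\#K_2)$.

Take a diagram of $K$ in which the band is thin, and label the arcs coming from $K_1\cup K_2$ by the images of their Wirtinger generators in this quotient. Give both edges of the band the same label. To define it, start with the label of the arc of $K_1$ at which the band is attached, and apply the Wirtinger rule whenever the band passes under $K_1\cup K_2$.

The two edges are oppositely oriented, so a strand passing under both of them recovers its label. At a twist of the band all labels are equal. At the far end, the label of the band agrees with that of $K_2$ because $m_1=m_2$. Thus all Wirtinger relations of $K$ hold, and the labels define the required epimorphism.
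\end{proof}

\section{Crossing changes}\label{sec:cross}

We now translate a crossing change into a commutation relation between two meridians, and recall the analogous statement for $2$-knots.

\begin{definition}[system of crossing changes]
A \emph{crossing ball} for $K$ is a $3$-ball $D$ together with an identification of $(D,D\cap K)$ with the standard two-string tangle with one crossing. A \emph{system of $k$ crossing changes} consists of $k$ disjoint crossing balls. Its result is the knot obtained by switching the crossing in each of them.
\end{definition}

\begin{remark}
A crossing ball may be thought of as a thin neighborhood of an arc joining two points of $K$. By general position, any sequence of $k$ crossing changes can be realized by such a system.
\end{remark}

The over-strand and one half of the under-strand in a crossing ball $D$ give a pair of positive meridians, defined up to simultaneous conjugation. We write this pair as $(\mu,g\mu g^{-1})$ and call $g\in\G(K)$ a \emph{chord} of $D$.

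\begin{lemma}[Common quotient]
\label{lem:quot}
Let $J$ be the result of a system of crossing changes on $K$ with chords $g_1,\dots,g_k$. Then the quotient of $\G(K)$ by the relations
$$[\mu,g_p\mu g_p^{-1}]=1,\qquad p=1,\dots,k,$$
is generated by the images of $\mr(J)$ meridians of $K$.
\end{lemma}

\begin{proof}
Choose a diagram of $K$ in which the crossing balls are neighborhoods of crossings. At each of these crossings use four Wirtinger generators: $a,a'$ for the halves of the over-strand and $x,x'$ for the halves of the under-strand. The relations at the crossing are $a'=a$ and $x'=a^{\pm1}xa^{\mp1}$. Together with $[a,x]=1$ they are equivalent to
$$a'=a,\qquad x'=x,\qquad [a,x]=1.$$
These relations are symmetric in the two strands. So our quotient is also a quotient of $\G(J)$, and the meridians of $J$ and of $K$ have the same set of images in it.
\end{proof}

\begin{definition}[sparse system]
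\label{def:sparse}
Fix summand balls $B_1,\dots,B_n$ for $K$. The \emph{support} of a crossing ball $D$ is the set $\{i\mid D\cap B_i\ne\varnothing\}$. A family of sets $S_1,\dots,S_k$ is \emph{sparse} if for all $p\ne q$ we have
$$|S_p\cap S_q|\le1\qquad\text{or}\qquad|S_p\cup S_q|\le2.$$
A system of crossing changes is \emph{sparse} if, for some choice of summand balls, the family of its supports is sparse.
\end{definition}

\begin{lemma}[Chords and supports]
\label{lem:supp}
A crossing ball with support $S$ has a chord in $G_S$.
\end{lemma}

\begin{proof}
If $D$ is the crossing ball, then $D\sm K\subset X_S$. Every small positive circle around $K$ that lies in $X_S$ is freely homotopic to $\mu$ within $X_S$: it can be slid along $K$ and over the boundary of each omitted ball. Thus both meridians of $D$, based by a common path in $X_S$, are conjugate to $\mu$ in $G_S$.
\end{proof}

\begin{definition}[Casson--Whitney number (\cite{JKRS21})]
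The \emph{Casson--Whitney number} of a smooth $2$-knot $F\subset S^4$ is the least number of Whitney moves in a generic regular homotopy from $F$ to the unknotted sphere.
\end{definition}

\begin{lemma}[Algebraic lower bound (\cite{JKRS21})]
\label{lem:cw}
If a $2$-knot has Casson--Whitney number at most $k$, then its group can be made infinite cyclic by adding $k$ relations, each saying that two meridians commute.
\end{lemma}

\section{Reflection representations}\label{sec:refl}

This section supplies a representation for each summand, together with the estimate that turns the dimension of a representation into a bound on the meridional rank.

\begin{definition}[reflection]
Let $V$ be a real or complex vector space with a symmetric bilinear form, which may be degenerate. A vector $w$ is a \emph{unit vector} if $\ip ww=1$. The \emph{reflection} in a unit vector $w$ is the isometry
$$s_w(x)=x-2\ip xw w.$$
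\end{definition}

Three properties follow at once from this formula. The image of $s_w-1$ is the line spanned by $w$. For every isometry $h$ we have $hs_wh^{-1}=s_{hw}$. Finally, $s_w$ and $s_{w'}$ commute if $\ip w{w'}=0$.

\begin{definition}[reflection representation]
A \emph{reflection representation} of $\G(K)$ is a homomorphism $\rho$ to the isometry group of such a space $V$, where $\rho(\mu)=s_v$ for a unit vector $v$ whose orbit spans $V$. It is \emph{Euclidean} if $V$ is real and the form is positive definite.
\end{definition}

\begin{dimlem}
If the image of a reflection representation on $V$ is generated by the images of $r$ meridians, then $r\ge\dim V$.
\end{dimlem}

\begin{proof}
The generators are reflections $s_{w_1},\dots,s_{w_r}$. Let $W$ be the span of $w_1,\dots,w_r$. Each generator preserves $W$ and acts trivially on $V/W$, so the whole image does the same. If $w$ is in the orbit of $v$, then $s_w$ belongs to the image, and therefore $w\in W$. The orbit spans $V$, so $W=V$.
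\end{proof}

\begin{lemma}[Traceless representations ({\cite[Corollary~7.17]{KM10}})]
\label{lem:km}
For every nontrivial knot $K$ there is an irreducible representation $\G(K)\to\SU(2)$ that takes $\mu$ to a matrix of trace zero.
\end{lemma}

\begin{lemma}[Euclidean representations]
\label{lem:eucl}
The group of a nontrivial knot $K$ has a Euclidean reflection representation of dimension $2$ or $3$. If $K$ has determinant one, then the dimension is $3$.
\end{lemma}

\begin{proof}
Compose the representation of Lemma~\ref{lem:km} with $\SU(2)\to\SO(3)$. Then $\mu$ becomes the rotation through $\pi$ about a unit vector $v\in\mathbb{R}^3$. Multiplying by the character $\G(K)\to\{\pm1\}$ that takes $\mu$ to $-1$, we obtain a homomorphism to $\Ort(3)$ that takes $\mu$ to $s_v$. Let $V$ be the span of the orbit of $v$. If $\dim V=1$, then all meridians have the same axis, so their images in $\SU(2)$ commute. This contradicts irreducibility. Hence the restriction to $V$ is a Euclidean reflection representation of dimension $2$ or $3$.

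Suppose that $\dim V=2$. The image contains two distinct reflections, so its rotation subgroup is a nontrivial abelian group. This is the image of the subgroup of index two in $\G(K)$, and the squares of meridians map trivially. It is therefore a quotient of the first homology group of the double branched cover of $K$. That group has order equal to the determinant of $K$, so the determinant is not one.
\end{proof}

\section{Gluing of representations}\label{sec:glue}

From Euclidean representations of the summands we construct a family of complex reflection representations of the sum. We then compute the leading term of the polynomial attached to a chord.

Let $K=K_1\#\dots\#K_n$ with all $K_i$ nontrivial. For each $i$ fix a representation $\rho_i$ of $\G(K_i)$ given by Lemma~\ref{lem:eucl}. We write its space as an orthogonal sum
$$V_i=\mathbb{R}v\oplus U_i,$$
using the same letter $v$ for all $i$. Let $\Gamma_i$ be the image of $\rho_i$, and write $s=\rho_i(\mu)$. For $h\in\Gamma_i$ we have the following two facts:
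\begin{itemize}
\item[(a)] $h$ commutes with $s$ if and only if $hv=\pm v$;
\item[(b)] $h$ fixes $U_i$ pointwise if and only if $h\in\{1,s\}$.
\end{itemize}

\begin{definition}[the groups $\Gamma_I$]
For $I\subset\{1,\dots,n\}$ let $\Gamma_I$ be the free product of the groups $\Gamma_i$, $i\in I$, amalgamated over $\{1,s\}$. In particular, $\Gamma_\varnothing=\{1,s\}$. Define an epimorphism
$$\pi_I\colon\G(K)\to\Gamma_I$$
by using $\rho_i$ on $\G(K_i)$ for $i\in I$, and by sending every meridian of $K_i$ to $s$ for $i\notin I$.
\end{definition}

\begin{remark}
If $I'\subset I$, then $\pi_{I'}$ is the composition of $\pi_I$ with a homomorphism $\Gamma_I\to\Gamma_{I'}$. For $i\in I\sm I'$, this homomorphism sends $h\in\Gamma_i$ to $1$ or to $s$ according as $\det h$ is $1$ or $-1$.
\end{remark}

\begin{definition}[glued form]
\label{def:form}
Choose a unit vector $u_i\in U_i$ for each $i\in I$. Let $y=(y_{ij})$ be a collection of complex numbers indexed by unordered pairs of distinct elements of $I$. Put
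$$V_I=\Big(\mathbb{R}v\oplus\bigoplus_{i\in I}U_i\Big)\otimes\mathbb{C}.$$
The \emph{glued form} $\ip{\cdot}{\cdot}_y$ is the symmetric complex bilinear form on $V_I$ that extends the given form on each $V_i$ and satisfies
$$\ip x{x'}_y=y_{ij}\ip x{u_i}\ip{x'}{u_j}\qquad\text{for }x\in U_i,\ x'\in U_j,\ i\ne j.$$
\end{definition}

Define a linear map $P_i\colon V_I\to V_i\otimes\mathbb{C}$ by
$$P_ix=x\quad\text{for }x\in V_i,\qquad P_ix=y_{ij}\ip x{u_j}u_i\quad\text{for }x\in U_j,\ j\ne i.$$
Then $\ip{P_ix}{x'}_y=\ip x{x'}_y$ for all $x\in V_I$ and $x'\in V_i$. Hence $V_I$ is the orthogonal direct sum of $V_i\otimes\mathbb{C}$ and $\ker P_i$. This holds for every $y$, including those for which the glued form is degenerate. For $h\in\Gamma_i$ put
\begin{equation}\label{eq:ext}
\sigma_y(h)=1+(h-1)P_i.
\end{equation}

\begin{lemma}[Glued representation]
\label{lem:glue}
For every $y$, formula~\eqref{eq:ext} defines a homomorphism $\sigma_y$ from $\Gamma_I$ to the isometry group of the glued form. The composition $\sigma_y\circ\pi_I$ is a reflection representation of $\G(K)$ on $V_I$.
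\end{lemma}

\begin{proof}
The operator $\sigma_y(h)$ acts as $h$ on $V_i\otimes\mathbb{C}$ and as the identity on $\ker P_i$. So it is an isometry, and $\sigma_y$ is a homomorphism on $\Gamma_i$. Moreover,
$$\sigma_y(s)x=x-2\ip{P_ix}v_y\,v=x-2\ip xv_y\,v,$$
which does not depend on $i$. Thus $\sigma_y$ is defined on the amalgamated product, and $\sigma_y(s)=s_v$. The span of the orbit of $v$ contains every $V_i$ with $i\in I$, so it is all of $V_I$.
\end{proof}

\begin{definition}[long word]
\label{def:long}
A product $h_1h_2\cdots h_m$, where $h_j\in\Gamma_{i_j}$ and $i_j\in I$, is a \emph{long word} if $m\ge2$, consecutive indices are distinct, no $h_j$ belongs to $\{1,s\}$, and neither $h_1$ nor $h_m$ commutes with $s$. The vectors $u_i$ are \emph{generic} for this word if
$$\ip{h_1u_{i_1}}v\ne0,\qquad\ip{h_mv}{u_{i_m}}\ne0,\qquad h_ju_{i_j}\ne u_{i_j}\quad\text{for }1<j<m.$$
\end{definition}

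\begin{remark}
By (a), the vectors $h_1^{-1}v$ and $h_mv$ are not multiples of $v$. Together with (b), this shows that each condition excludes a proper linear subspace of some $U_i$. Hence the vectors $u_i$ can be chosen generic for finitely many long words at once.
\end{remark}

\begin{leadlem}
Let $\gamma=h_1\cdots h_m$ be a long word, and let the vectors $u_i$ be generic for it. Then
$$f_\gamma(y)=\ip{\sigma_y(\gamma)v}v_y$$
is a polynomial of degree exactly $m-1$. It involves only the variables $y_{ij}$ with $i,j\in\{i_1,\dots,i_m\}$.
\end{leadlem}

\begin{proof}
Put $w_j=\sigma_y(h_j\cdots h_m)v$. Then $w_m=h_mv\in V_{i_m}$ does not depend on $y$, and
\begin{equation}\label{eq:rec}
w_j=w_{j+1}+(h_j-1)P_{i_j}w_{j+1}\qquad\text{for }j<m.
\end{equation}
The operators $P_i$ are affine functions of $y$. By induction, $w_j$ is a polynomial in $y$ of degree at most $m-j$, takes values in the complex span of $V_{i_j},\dots,V_{i_m}$, and involves only variables with both indices among $i_j,\dots,i_m$. The number $f_\gamma(y)$ is the coefficient of $v$ in $w_1$. This proves the last assertion and the inequality $\deg f_\gamma\le m-1$.

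Let $t_j$ be the homogeneous part of $w_j$ of degree $m-j$. For $j<m$, the only contribution to $t_j$ in~\eqref{eq:rec} comes from applying the part of $P_{i_j}$ that is linear in $y$ to $t_{j+1}$. In particular, every $t_j$ takes values in $V_{i_j}\otimes\mathbb{C}$. Since $i_j\ne i_{j+1}$, we get
$$t_j=y_{i_ji_{j+1}}\ip{t_{j+1}}{u_{i_{j+1}}}\,(h_j-1)u_{i_j}.$$
Therefore the homogeneous part of $f_\gamma$ of degree $m-1$ is
$$\ip{h_1u_{i_1}}v\cdot\prod_{j=2}^{m-1}\ip{(h_j-1)u_{i_j}}{u_{i_j}}\cdot\ip{h_mv}{u_{i_m}}\cdot\prod_{j=1}^{m-1}y_{i_ji_{j+1}}.$$
For an isometry $h$ of a Euclidean space we have $\ip{(h-1)u}u=-\frac12\|hu-u\|^2$. So all the scalar factors are nonzero by genericity.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:main}

We first prove a statement about the group of a connected sum, from which all four theorems follow. The notation of Section~\ref{sec:glue} remains in force.

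\begin{comlem}
Let $K=K_1\#\dots\#K_n$ with all $K_i$ nontrivial. Let $S_1,\dots,S_k$ be a sparse family of subsets of $\{1,\dots,n\}$, and let $g_p\in G_{S_p}$. Suppose that the quotient of $\G(K)$ by the relations
\begin{equation}\label{eq:rel}
[\mu,g_p\mu g_p^{-1}]=1,\qquad p=1,\dots,k,
\end{equation}
is generated by the images of $r$ meridians. Then $r\ge n-k+1$. If all $K_i$ have determinant one, then $r\ge2(n-k)+1$.
\end{comlem}

\begin{proof}
Say that an index $p$ is \emph{settled} for a set $I\subset\{1,\dots,n\}$ if $\pi_I(g_p)$ commutes with $s$. An index settled for $I$ is also settled for every subset of $I$. Call $I$ \emph{admissible} if at least $n-|I|$ indices are settled for it. The full set is admissible. Fix an admissible set $I$ that is minimal with respect to inclusion. There are only $k$ indices, so
\begin{equation}\label{eq:size}
|I|\ge n-k.
\end{equation}

\medskip
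\noindent\emph{Step 1: every unsettled index gives a long word.}
Let $p$ be unsettled for $I$. The element $\pi_I(g_p)$ lies in the subgroup generated by $s$ and the groups $\Gamma_i$ with $i\in S_p\cap I$. Write
$$\pi_I(g_p)=z\,h_1\cdots h_m\,z',$$
where $z,z'\in\Gamma_I$ commute with $s$, each $h_j$ lies in $\Gamma_{i_j}$ for some $i_j\in S_p\cap I$, and $m$ is as small as possible. Since $p$ is unsettled, $m\ge1$.

Suppose that $m=1$, and put $I'=I\sm\{i_1\}$. In $\Gamma_{I'}$ the element $h_1$ becomes $1$ or $s$, while the images of $z$ and $z'$ still commute with $s$. So $p$ is settled for $I'$. Then $I'$ is admissible, which contradicts the choice of $I$. Thus $m\ge2$.

The product $\gamma_p=h_1\cdots h_m$ is now a long word by the minimality of $m$. Indeed, two consecutive factors with the same index could be merged, a factor in $\{1,s\}$ could be merged with a neighbor, and a first or last factor commuting with $s$ could be absorbed into $z$ or $z'$. We also have
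\begin{equation}\label{eq:conj}
\pi_I\big([\mu,g_p\mu g_p^{-1}]\big)=z\,[s,\gamma_ps\gamma_p^{-1}]\,z^{-1}.
\end{equation}

\medskip
\noindent\emph{Step 2: distinct unsettled indices $p$ and $q$ satisfy $|S_p\cap S_q\cap I|\le1$.}
Otherwise, by sparseness, $S_p=S_q$ is a two-element subset of $I$. Put $I'=I\sm S_p$. Both $\pi_{I'}(g_p)$ and $\pi_{I'}(g_q)$ lie in $\{1,s\}$, so both indices are settled for $I'$. Again $I'$ is admissible, a contradiction.

\medskip
\noindent\emph{Step 3: the representation.}
Choose vectors $u_i$ that are generic for all the words $\gamma_p$. By the Leading Term Lemma, each $f_{\gamma_p}$ is a nonconstant complex polynomial in the variables $y_{ij}$ with $i,j\in S_p\cap I$. By Step~2, no variable occurs in two of these polynomials. Hence they have a common zero $y$. If all indices are settled, we take any $y$.

For an unsettled index $p$, the unit vectors $v$ and $\sigma_y(\gamma_p)v$ are orthogonal. So the reflections $\sigma_y(s)$ and $\sigma_y(\gamma_ps\gamma_p^{-1})$ commute. By~\eqref{eq:conj}, the representation $\sigma_y\circ\pi_I$ satisfies the $p$-th relation in~\eqref{eq:rel}. For a settled index, that relation already holds in $\Gamma_I$.

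Thus $\sigma_y\circ\pi_I$ factors through the quotient by the relations~\eqref{eq:rel}, and its image is generated by the images of $r$ meridians. Lemma~\ref{lem:glue} and the Dimension Lemma give
$$r\ge\dim V_I=1+\sum_{i\in I}\dim U_i.$$
By Lemma~\ref{lem:eucl}, $\dim U_i\ge1$ for every $i$, and $\dim U_i=2$ if $K_i$ has determinant one. Both inequalities now follow from~\eqref{eq:size}.
\end{proof}

\begin{remark}
A family consisting of one set is always sparse. So for $k=1$ the lemma applies to a commutation relation between any two meridians of $K$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $K'$ be the connected sum, and let $\varphi\colon\G(K)\to\G(K')$ be an epimorphism taking meridians to meridians. By Lemma~\ref{lem:quot}, there are meridians $a$ and $x$ of $K$ such that the quotient of $\G(K)$ by $[a,x]=1$ is generated by the images of $\mr(J)$ meridians. This quotient maps onto the quotient of $\G(K')$ by $[\varphi(a),\varphi(x)]=1$. The latter group is therefore generated by the images of $\mr(J)$ meridians of $K'$. It remains to apply the Commutation Lemma with $k=1$.
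\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $S_1,\dots,S_k$ be the supports of the crossing balls. By Lemma~\ref{lem:supp}, we can choose chords $g_p\in G_{S_p}$. By Lemma~\ref{lem:quot}, the hypothesis of the Commutation Lemma holds with $r=\mr(J)$, and this gives both inequalities. If $J$ is the unknot, then $\mr(J)=1$, and hence $k\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The group of $K$ is nonabelian, so $K$ is nontrivial. By Theorem~\ref{thm1} with $n=2$, every knot obtained from $K$ by one crossing change has meridional rank at least two, so it is nontrivial as well. Hence $\un(K)\ge2$. The statement about band sums follows from Lemma~\ref{lem:band}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Spinning preserves the knot group together with its meridians, see~\cite{Ar25}. Suppose that the spin of a composite knot $K$ has Casson--Whitney number at most one. By Lemma~\ref{lem:cw}, one commutation relation between meridians makes $\G(K)$ infinite cyclic. This quotient is the abelianization, so it is generated by the image of $\mu$. That contradicts the Commutation Lemma with $n=2$ and $k=1$.
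\end{proof}

\begin{remark}
The bounds in Theorems~\ref{thm1} and~\ref{thm2} are sharp for all $1\le k\le n$. By~\cite{Schu54}, the quantity $\br-1$ is additive under connected sum. Untying $k$ summands in a sum of $n$ trefoils is a sparse system of $k$ crossing changes, and it leaves a knot of bridge number $n-k+1$. The Kinoshita--Terasaka knot has determinant one, unknotting number one, and bridge number three. Using it in place of the trefoil leaves a knot of bridge number $2(n-k)+1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ar25} E.~Artin, \emph{Zur Isotopie zweidimensionaler Fl\"achen im $R_4$}, Abh. Math. Sem. Univ. Hamburg \textbf{4} (1925), 174--177.

\bibitem{BBK21} S.~Baader, R.~Blair, and A.~Kjuchukova, \emph{Coxeter groups and meridional rank of links}, arXiv:1907.02982.

\bibitem{BK20} S.~Baader and A.~Kjuchukova, \emph{Symmetric quotients of knot groups and a filtration of the Gordian graph}, arXiv:1711.08144.

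\bibitem{BMS87} G.~Baumslag, J.~W. Morgan, and P.~B. Shalen, \emph{Generalized triangle groups}, Math. Proc. Cambridge Philos. Soc. \textbf{102} (1987), 25--31.

\bibitem{BCJTT17} R.~Blair, M.~Campisi, J.~Johnson, S.~A. Taylor, and M.~Tomova, \emph{Neighbors of knots in the Gordian graph}, Amer. Math. Monthly \textbf{124} (2017), 4--23.

\bibitem{BH25} M.~Brittenham and S.~Hermiller, \emph{Unknotting number is not additive under connected sum}, arXiv:2506.24088.

\bibitem{BH26} M.~Brittenham and S.~Hermiller, \emph{Unknotting number and connected sums: The knots $4_1$ and $5_1$}, arXiv:2601.18757.

\bibitem{Cor14} C.~R. Cornwell, \emph{Knot contact homology and representations of knot groups}, arXiv:1303.4943.

\bibitem{Cor15} C.~R. Cornwell, \emph{Character varieties of knot complements and branched double-covers via the cord ring}, arXiv:1509.04962.

\bibitem{DKT26} A.~Dranowski, Y.~Kabkov, and D.~Tubbenhauer, \emph{Unknotting number is strictly subadditive for the trefoil}, arXiv:2611.29233.

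\bibitem{FHR88} B.~Fine, J.~Howie, and G.~Rosenberger, \emph{One-relator quotients and free products of cyclics}, Proc. Amer. Math. Soc. \textbf{102} (1988), 249--254.

\bibitem{IPT26} H.~Imori, J.~Park, and M.~Taniguchi, \emph{Unknotting number, ribbon concordance, and singular instantons}, arXiv:2607.12768.

\bibitem{Jab26} M.~Jab\l onowski, \emph{Topological stabilization and algebraic unknotting numbers of $2$-knots}, arXiv:2612.06088.

\bibitem{JKRS21} J.~Joseph, M.~Klug, B.~Ruppik, and H.~Schwartz, \emph{Unknotting numbers of $2$-spheres in the $4$-sphere}, J. Topol. \textbf{14} (2021), 1321--1350.

\bibitem{Kir97} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in: Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.2, Amer. Math. Soc., 1997, 35--473.

\bibitem{KM10} P.~Kronheimer and T.~Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. \textbf{84} (2010), 301--364.

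\bibitem{Ng05} L.~Ng, \emph{Knot and braid invariants from contact homology II}, Geom. Topol. \textbf{9} (2005), 1603--1637.

\bibitem{Sch85} M.~Scharlemann, \emph{Unknotting number one knots are prime}, Invent. Math. \textbf{82} (1985), 37--55.

\bibitem{ST89} M.~Scharlemann and A.~Thompson, \emph{Link genus and the Conway moves}, Comment. Math. Helv. \textbf{64} (1989), 527--535.

\bibitem{Schu54} H.~Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. \textbf{61} (1954), 245--288.

\bibitem{Wen37} H.~Wendt, \emph{Die gordische Aufl\"osung von Knoten}, Math. Z. \textbf{42} (1937), 680--696.

\bibitem{Ya08} Z.~Yang, \emph{Unknotting number of the connected sum of $n$ identical knots}, J. Knot Theory Ramifications \textbf{17} (2008), 253--255.

\bibitem{Zh91} X.~Zhang, \emph{Unknotting number one knots are prime: a new proof}, Proc. Amer. Math. Soc. \textbf{113} (1991), 611--612.

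\end{thebibliography}

\end{document}
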